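\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem*{remark}{Remark}
\newcommand{\F}{\mathbb F}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}\newcommand{\cB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Kh}{Kh}\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\SU}{SU}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\grad}{grad}

\title{Khovanov homology as an instanton homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Let $\Kh(K)$ denote the Khovanov homology \cite{Kh} of a link $K\subset S^3$, with coefficients in $\F=\Z/2$. It has a homological grading $h$, and each component of $K$ gives an operator $X_i$ of square zero. Kronheimer and Mrowka \cite{KM-unknot,KM-filt} showed that their singular instanton homology $I^\sharp(K)$ is computed by a filtered deformation of the Khovanov complex of the mirror image $K^\dagger$. The deformation is not trivial: the last section of \cite{KM-filt} finds a non-zero higher differential for the $(4,5)$-torus knot. In this paper we construct an instanton homology which is isomorphic to Khovanov homology itself.

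We use unitary connections of rank $N$, with fixed determinant, whose holonomy around $K$ is a \emph{reflection}, conjugate to $\mathrm{diag}(-1,1,\dots,1)$. We frame these connections twice. The bundle is given a frame at a basepoint, and the $(-1)$-eigenline of the reflection is trivialized along the whole of $K$. Let $I_N$ be the Floer homology, over $\F$, of the Chern--Simons functional on this space. The group $H^1(K;\Z)$ acts on it by changing the trivialization.

\begin{theorem}\label{thm:exists}
Let $K$ be a link with $\ell$ components in an oriented integer homology sphere $Y$, and let $N\ge \ell+4$. Then $I_N(Y,K)$ is defined. It is a finitely generated module over $\F[H^1(K;\Z)]=\F[T_1^{\pm1},\dots,T_\ell^{\pm1}]$ with a relative $\Z/2N$ grading, and its isomorphism class depends only on $(Y,K)$ and $N$.
\end{theorem}

\begin{theorem}\label{thm:main}
Let $K\subset S^3$ have a diagram with $n$ crossings, in which every component meets a crossing. For every $N\ge 3n+5$ there is an isomorphism
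\[ I_N(S^3,K)\cong \Kh(K^\dagger). \]
It carries the Floer grading to $-h$, up to an overall shift, and it carries $T_i$ to $1+X_i$.
\end{theorem}

Since $h$ takes values in an interval of length $n$, nothing is lost by reducing it modulo $2N$.

The critical points of the Chern--Simons functional come from representations of the link group. So the theorem bounds Khovanov homology from \emph{above} in terms of the group, which the spectral sequence of \cite{KM-unknot} cannot do. For a knot $K$, let $O_K$ be the quotient of the knot group by the square of a meridian. Call a unitary representation $\rho$ of $O_K$ a \emph{reflection representation} if the meridian acts by a reflection. Call it \emph{rigid} if $H^1(O_K;\rho)$ and $H^1(O_K;\rho\otimes\rho^*)$ both vanish.

\begin{corollary}\label{cor:reps}
If the irreducible reflection representations of a knot $K$ are all rigid, then
\[ \dim\Kh(K)\le\sum_\rho 2^{\operatorname{rank}\rho}, \]
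where the sum is over their isomorphism classes.
\end{corollary}

Equality holds for two-bridge knots.

Singular instanton homology of rank $N$, with this holonomy among others, was introduced in \cite{KM-yaft} and studied further in \cite{Xie}. There reducible connections are avoided by a connected sum with $T^3$. The use of a frame at a basepoint is proposed in \cite[section 1.3]{KM-yaft}, where bubbling at the basepoint is named as the obstacle. We remove that obstacle in section~\ref{sec:bubbles}. For rank $2$, framed theories are constructed in \cite{AB,ME}, and with a framing at a point of the knot in \cite{DS}. Khovanov homology has a symplectic description over $\mathbb Q$ \cite{AS}, and Witten \cite{Wi} has conjectured a gauge-theoretic one using different equations. We know of no earlier proof that it is isomorphic to a gauge-theoretic Floer homology.

Rank $N$ is usually associated with $\mathfrak{sl}(N)$ homology \cite{KM-yaft,Wang}, so we say why $\mathfrak{sl}(2)$ appears. The computation in section~\ref{sec:unlinks} can be read as a relation $x^N=T+T^{-1}$, where $x$ is the first Chern class of the eigenline. Putting $T=1$ gives $\F[x]/(x^N)$. Trivializing the eigenline puts $x=0$ instead, which leaves $\F[T]/(T+1)^2$. This is Khovanov's algebra for every $N$, while the period of the grading grows with $N$ until there is no room for a higher differential. The exchange of $x$ and $T$ was suggested by the symmetry of triply graded homology \cite{GHM}, but the proof does not use it.

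\begin{remark}
We work only modulo $2$, and we do not recover the quantum grading. We also do not claim that $I_N(Y,K)$ stabilizes in $N$ when $Y\ne S^3$.
\end{remark}

Sections \ref{sec:complex} and \ref{sec:bubbles} construct $I_N$, and section~\ref{sec:unlinks} computes it for unlinks. Sections \ref{sec:cube} and \ref{sec:drop} set up a cube of resolutions and prove an unoriented skein triangle. The cobordisms and families of metrics used there are those of \cite{KM-unknot}, but the maps and the proof of exactness are different. Section~\ref{sec:proofs} completes the proofs, and the last section gives examples.

\section{The framed complex}\label{sec:complex}

\paragraph{Configurations.}
Give $Y$ an orbifold metric with cone angle $\pi$ along $K$. Let $\epsilon$ be the flat orbifold line bundle with holonomy $-1$ on every meridian, and put $E=\epsilon\oplus\C^{N-1}$. We consider unitary orbifold connections $A$ in $E$ that induce the flat connection on $\det E=\epsilon$. Let $\mathcal G$ be the group of automorphisms of determinant $1$. Along $K$ the isotropy group acts on $E$ by a reflection. If $E^-$ is its $(-1)$-eigenbundle, then
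\[ \cL=\Hom(\epsilon,E^-) \]
is an ordinary line bundle on $K$, and $A$ gives it a connection. The same definitions apply to the surfaces in $4$-manifolds used below, whether or not they are orientable.

Fix $y\in Y\setminus K$ and a finite set $P\subset K$ meeting every component. Let $\phi$ denote a unitary frame of determinant $1$ in $E_y$, and let $\tau=(\tau_p)_{p\in P}$ denote unit vectors in the lines $\cL_p$. Put
\[ \cB=\{(A,\phi)\}/\mathcal G,\qquad \cB_P=\{(A,\phi,\tau)\}/\mathcal G. \]
The gauge group acts freely, and $\cB_P\to\cB$ is a torus bundle.

By a \emph{section} we mean a homotopy class, rel $P$, of extensions of $\tau$ to a unit section of $\cL$ over $K$. Sections form a covering space $\hat\cB_P\to\cB_P$ with group $H^1(K,P;\Z)$. This covering has the homotopy type of the space described in the introduction. Its group ring $\Lambda$ over $\F$ is a Laurent polynomial ring, with one variable $T_a$ for each arc $a$ of $K\setminus P$.

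On a cobordism, write $\kappa=(8\pi^2)^{-1}\int\operatorname{tr}(F_A\wedge F_A)$. For two connections with the same limits, the differences in $\kappa$ and in formal dimension satisfy
\begin{equation}\label{eq:monotone}
 \Delta\kappa\in\tfrac12\Z,\qquad \Delta\dim=4N\,\Delta\kappa .
\end{equation}
Indeed, $2\Delta\kappa$ is a second Chern number on the branched double cover. The fixed-point terms in the equivariant index theorem do not change, since they involve only the ranks and rational first Chern classes of complexified real bundles. This is the monotonicity of \cite{KM-yaft}.

\paragraph{Perturbations.}
We first add to $\CS$ a holonomy perturbation in the sense of \cite{KM-yaft}. This is a sum of cylinder functions, which are invariant functions of holonomies averaged over tubes of loops in $Y\setminus K$. Write $\CS'$ for the result.

\begin{lemma}
For a generic holonomy perturbation, the critical set of $\CS'$ in $\cB$ is a compact Morse--Bott manifold. For an unlink in $S^3$, this holds with no perturbation.
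\end{lemma}

\begin{proof}
For $K$ empty, the generic critical set is a finite union of non-degenerate orbits by \cite[section 4]{BZ}. We give the argument in a form that allows $K$. Let $A$ be a critical point with stabilizer $H$, and let $\mathcal K$ be the kernel of the Hessian on the Coulomb slice. Choose finitely many loops whose holonomy at $A$ has stabilizer $H$, and whose linearized holonomy embeds $\mathcal K$ in the normal space to the conjugation orbit.

Invariant functions of these holonomies have arbitrary derivative along $\mathcal K^H$. So the universal critical set with stabilizer $H$ is a manifold, Fredholm of index $0$ over the space of perturbations. The critical values of this projection are meagre. At a regular point, perturb by the squared distance from the conjugation orbit, averaged over thin tubes. This moves $A$ at an arbitrarily small rate and strictly increases every zero eigenvalue of the Hessian. So near such a point the degenerate critical points lie on finitely many Lipschitz hypersurfaces, whose images are meagre too. Compactness is Uhlenbeck's theorem.

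For a $k$-component unlink the orbifold group is a free product of $k$ groups of order $2$. The critical set is $(\C P^{N-1})^k$, and its Zariski tangent spaces are its tangent spaces.
\end{proof}

We always take $\CS'=\CS$ for unlinks. To make reducible trajectories regular we use a second perturbation, which depends on $\phi$ and is not a gradient. Its basic terms are the $1$-forms
\begin{equation}\label{eq:term}
 w\longmapsto \chi(A)\,g(A,\phi)\;\omega(w)\otimes\phi_w\,\xi\,\phi_w^{-1}.
\end{equation}
Here $\xi\in\mathfrak{su}(N)$, and $\omega$ is a real $1$-form supported in a small ball in $Y\setminus K$. The frame $\phi_w$ is the parallel transport of $\phi$ along a smooth family of paths from $y$ to $w$. The function $g$ is a smooth function of finitely many based holonomies, written in the frame $\phi$. Finally, $\chi$ is a smooth function of finitely many cylinder functions, which vanishes near the values these take on the critical set.

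By Uhlenbeck compactness in dimension $3$, $\|\grad\CS'\|_{L^2}$ is bounded below on the support of $\chi$. Take a countable dense family of basic terms, and let $\sigma$ be a linear combination whose coefficients decay rapidly enough. Then $\sigma$ is smooth as a map from $C^0$ to $C^0$, with bounded derivatives. It vanishes to second order on the critical set, and
\[ \sup|\sigma(A,\phi)|\le\delta\,\|\grad\CS'(A)\|_{L^2} \]
with $\delta$ as small as we like.

A \emph{trajectory} is a finite-energy solution on $\R\times Y$ of the equation which in temporal gauge reads
\[ \dot A=-\grad\CS'(A)+\sigma(A,\phi), \]
with $\phi$ parallel along $\R\times\{y\}$ and $\tau$ parallel along $\R\times P$. The functional $\CS'$ decreases along it at a rate of at least $\frac12\|\grad\CS'\|^2$. We use connections of class $L^p_1$ with $p>4$, so that holonomies are smooth functions and the derivative of $\sigma$ is compact. Note that $\tau$ does not enter the equation.

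Let $Z\subset\cB_P$ be the critical manifold. Choose a Morse--Smale gradient-like field on $Z$ which projects to one on the critical manifold in $\cB$. A \emph{cascade} \cite{Fr} is a finite chain of flow segments in $Z$ alternating with non-constant trajectories. The complex $C(K,P)$ is spanned over $\F$ by the lifts to $\hat\cB_P$ of the zeros of the vector field. Its differential counts isolated cascades. It is a free $\Lambda$-module of finite rank, with a relative $\Z/2N$ grading by \eqref{eq:monotone}.

\paragraph{Cobordisms.}
Our cobordisms $(W,\Sigma)$ have one outgoing end and at most two incoming ends. They carry the following data.
\begin{itemize}
\item A tree $\Gamma\subset W\setminus\Sigma$ which runs out along the basepoint in each end. It may have free ends, and it has at most one branch point, which is trivalent. The frame $\phi$ is parallel along $\Gamma$.
\item For each marked point of the outgoing end, a tree in $\Sigma$ along which $\tau_p$ is parallel.
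\item Some number $r$ of \emph{chords}. These are disjoint arcs in $\Sigma$, each joining two of the latter trees. We require that parallel transport in $\cL$ along a chord carry one vector $\tau_p$ to the other.
\end{itemize}
The effect on sections will be specified in each case.

On $W$ we add further perturbations $\omega(w)\otimes\phi_w\xi\phi_w^{-1}$, with $\omega$ a self-dual form and with coefficients decaying rapidly on the ends. Now $\phi_w$ is transported from a point of $\Gamma$ that varies with $w$. We choose the paths so that any given point of $W$ lies on them for only a null set of $w$.

A \emph{configuration} is either a cascade between two zeros, or a solution on $W$ joined by a cascade to a zero at each end. We also use compact families of metrics, broken along necks. A neck of infinite length carries a cascade, whose length is a further parameter of the family. The perturbations form a convex set, so they can be chosen inductively over the faces.

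In all our cobordisms, the vectors $\tau$ are subject to at most $|P|$ conditions at the outgoing end, $r$ chord conditions, and four matching conditions between two incoming ends. We assume throughout that
\begin{equation}\label{eq:bound}
 2N>|P|+r+6 .
\end{equation}
So if a configuration has formal dimension at most $1$, then forgetting $\tau$ gives one of formal dimension less than $2N-1$.

We use the following standard analysis without repeating it.
\begin{itemize}
\item At a Morse--Bott critical set in a framed configuration space, finite-energy solutions converge exponentially, the equations are Fredholm in weighted spaces, and regular solutions can be glued \cite{MMR,AB,Do,ME}.
\item If the perturbations are uniformly bounded, a sequence of solutions of bounded energy has a subsequence converging to a broken limit, in $C^0$ away from finitely many bubble points \cite{Kr,KM-yaft}.
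\end{itemize}
These apply to orbifolds by working equivariantly in charts. What remains to be proved is transversality, and that bubbles on $\Gamma$ contribute nothing.

\section{Bubbling at the basepoint}\label{sec:bubbles}

If a bubble forms on $\Gamma$, the limiting frame may be discontinuous there. An arbitrary discontinuity would add $N^2-1$ parameters, far more than the $4N$ which the bubble removes. The next lemma shows that the discontinuity is far from arbitrary.

\begin{lemma}\label{lem:jump}
Let $A_j$ be a sequence of solutions converging as above, and let charge $k$ concentrate at $x\in\Gamma$. After passing to a subsequence, the frames converge to a parallel frame on each edge of $\Gamma\setminus\{x\}$ near $x$. Their limits at $x$ differ by elements of $\SU(U)$, for a single subspace $U\subset E_x$ of dimension at most $2k$.
\end{lemma}

\begin{proof}
Since $F^+$ is bounded, every rescaled limit at $x$ is an instanton on $\R^4$. Iterated rescaling divides a ball of small radius $\delta$ about $x$ into regions of two kinds. On the first kind, the connections converge to compact parts of finitely many instantons, which are arranged in a tree. The second kind are necks, conformally close to $[0,l]\times S^3$, whose unit-length pieces have energy at most $\eta$. Both $\delta$ and $\eta$ can be taken arbitrarily small.

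Let $\mathcal E(s)$ be the energy on $[s,l-s]\times S^3$. A connection of small curvature on $S^3$ has $|\CS|\le C\int|F|^2$. So Stokes' theorem and the bound on $F^+$ give
\[ \mathcal E(s)\le -C\mathcal E'(s)+C\delta^4e^{-4s}. \]
Hence $\mathcal E(s)\le C(\eta+\delta^4)e^{-cs}$ for some $c>0$. Patching Coulomb gauges on the unit-length pieces gives a gauge on the neck in which
\[ |A_j|\le C(\eta+\delta^4)^{1/2}e^{-c'\min(s,\,l-s)} . \]
The length of $\Gamma$ in each piece is bounded. So parallel transport along $\Gamma$ across a neck is arbitrarily close to the identity in this gauge. The necks also retain no energy, so the charges of the instantons add up to $k$.

An instanton of rank $N$ and charge $k'$ has at least $N-2k'$ independent parallel sections. To see this, recall that its ADHM data \cite[section 3.3]{DK} include two linear maps $\C^N\to\C^{k'}$. Their common kernel splits off as a trivial summand.

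Now work from the innermost instantons outwards, identifying fibres across the necks by the gauges above. We obtain a subspace of $E_x$, of codimension at most $2k$, whose vectors extend to parallel sections over every instanton of the tree. Limiting parallel transport from one edge of $\Gamma$ to another fixes these vectors, and it has determinant $1$. Take $U$ to be the orthogonal complement.
\end{proof}

Accordingly, a \emph{jump of charge $k$} consists of a point of $\Gamma$, a subspace $U\subset\C^N$ of dimension $m=\min(2k,N)$, and an element $g\in\SU(U)$. At that point $\phi$ is replaced by $\phi g$. A jump at the branch point has two elements of $\SU(U)$. Jumps are also allowed along the flow segments of a cascade. Counting its position, a jump has
\begin{equation}\label{eq:count}
 2mN-m^2\quad\text{or}\quad 2mN-2
\end{equation}
parameters, on an edge or at the branch point respectively. Both numbers lie between $2N$ and $4Nk-2$.

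Along a bubbling sequence the perturbations converge almost everywhere and are bounded. So by Lemma~\ref{lem:jump} the limit solves the same equations, with jumps. We include the parameters of the jumps in the formal dimension.

A cascade with jumps determines a piecewise continuous path in $\cB$. If the path leaves the critical set, call the cascade \emph{simple} when no non-critical point is visited twice. If it does not, call the cascade simple when no jump lands on a point already visited.

\begin{lemma}\label{lem:regular}
For generic data, every space of configurations with jumps whose cascades are simple is regular. This holds both with and without the vectors $\tau$.
\end{lemma}

\begin{proof}
On a cobordism, the perturbations span a dense subspace of $L^p$. So the universal moduli space is a manifold, and the limits on the ends and the holonomies along the chords define a submersion on it.

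Next consider a simple cascade that leaves the critical set. Take a functional that annihilates the image of the universal linearized equations and evaluation maps of its trajectories. Let $\psi$ be the part of it dual to the equations. The functions $g$ in \eqref{eq:term} separate points of $\cB$, and at each non-critical point some $\chi$ is non-zero. Since the cascade is simple, $\psi$ vanishes at almost every non-critical time.

Variations of $A$ at such times change the holonomies along the marked lines arbitrarily. So the functional annihilates those changes, and $\psi$ satisfies the adjoint equation with no source on the lines. The derivative of $\sigma$ does not appear in this equation, because it is zero at critical times. On an interval of critical times the equation is translation-invariant and $\psi$ vanishes at an endpoint, so $\psi$ vanishes there too. The functional is therefore zero. Flow segments and jumps are families of diffeomorphisms of the critical manifold, so the universal space of such cascades is a manifold which submerses onto its pair of endpoints.

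Finally, if a simple cascade stays in the critical set, we move the vector field by a fibre-preserving diffeomorphism. The landing point of each jump can be moved independently of all earlier endpoints. So the jump conditions are transverse. The Sard--Smale theorem completes the proof, with the vector fields chosen first.
\end{proof}

\begin{proposition}\label{prop:compact}
Assume \eqref{eq:bound}. For generic data, the configurations of formal dimension at most $1$ are regular, and no sequence of them bubbles.
\end{proposition}

\begin{proof}
First forget $\tau$. If a cascade is not simple, delete the part between two visits to the same point, as is done for pearls in \cite{BC}. The deleted part has $\kappa>0$ or contains a jump. So the formal dimension drops by at least $2N$, by \eqref{eq:monotone} and \eqref{eq:count}. After finitely many deletions all cascades are simple. By Lemma~\ref{lem:regular}, no configuration has formal dimension less than $-1$, which is the value for a constant path. It follows that those of formal dimension less than $2N-1$ have only simple cascades. This proves regularity.

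Now take a limit of our configurations, still forgetting $\tau$. A bubble of charge $k$ off $\Sigma$ lowers the formal dimension by $4Nk$, and its jump, if any, restores at most $4Nk-2$. A bubble on $\Sigma$ lowers it by at least $2N$, which would take it below $-1$. So there are no bubbles on $\Sigma$. The vectors $\tau$ therefore converge, and the limit satisfies all the conditions on them. If there were any bubble at all, we would obtain a regular configuration of formal dimension at most $1-2$, and there is none.
\end{proof}

By gluing, $d^2=0$. Each family of cobordisms defines a map whose commutator with $d$ is the sum of the maps of its codimension-one faces.

Unroll the grading of $C(K,P)$ to $\Z$. By \eqref{eq:monotone}, each generator then has a real value of $\CS'$, and only finitely many values occur in each degree. This \emph{energy filtration} gives a convergent spectral sequence. Its first page is a periodic sum of copies of $H_*(\hat Z)$, where $\hat Z$ is the preimage of $Z$ in $\hat\cB_P$.

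\begin{lemma}\label{lem:leading}
Suppose either that $W$ is a product with the same $\CS'$ at both ends, or that the ends of $W$ are unlinks and all flat connections on $W$ are regular. If the perturbation on $W$ is small, then its map preserves the energy filtration. On the first page, the map pulls back to the manifold of constant or flat solutions, intersects with the chord conditions, and pushes forward.
\end{lemma}

\begin{proof}
As the perturbation tends to zero, solutions along which $\CS'$ does not drop converge to the constant or flat ones. These form a compact regular manifold, so the implicit function theorem applies.
\end{proof}

The obstruction space at a flat connection is a maximal positive subspace for the intersection form on $H^2(W;\operatorname{ad})$. So the connection is regular if it extends to a flat connection on a larger orbifold where this form has no positive part. This is the case for a $4$-ball containing standard disks, where $H^2$ vanishes with all flat coefficients.

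\begin{proof}[Proof of Theorem~\ref{thm:exists}]
Define $I_N(Y,K)$ as the homology of $C(K,P)$, with one marked point on each component. On a product cobordism we carry sections across by homotopy. If the data at the two ends agree, the induced map is an isomorphism by Lemma~\ref{lem:leading}. It is idempotent by gluing, so it is the identity. Hence the maps between different choices of data are mutually inverse.
\end{proof}

Any larger $P$ satisfying \eqref{eq:bound} gives the same homology. Forgetting a marked point defines a map of the spaces $\hat Z$ with fibre $\R$, so Lemma~\ref{lem:leading} shows that it induces an isomorphism. Each $T_a$ acts as the variable of its component, or its inverse.

\section{Unlinks}\label{sec:unlinks}

Let $U_k\subset S^3$ be the $k$-component unlink. At a flat connection, a section has a real angle of rotation $\theta_a$ along each arc, measured against parallel transport. Thus
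\[ \hat Z=(S^{2N-1})^k\times\{(\theta_a): \text{the sum around each component is in }2\pi\Z\}. \]
Let $\one$ be a Morse cycle representing $(S^{2N-1})^k\times\{0\}$. The dimension of $Z$ exceeds that of $\one$ by $|P|-k<2N-1$. So solutions with $\kappa>0$ contribute nothing to $d\one$, and $\one$ is a Floer cycle. For the same reason, if the leading term of a cobordism map takes the value $\one$, then there are no further terms.

\begin{lemma}\label{lem:unknot}
The class $\one$ generates $I_N(U_1)$, and $I_N(U_1)\cong\F[T^{\pm1}]/(T+T^{-1})$.
\end{lemma}

\begin{proof}
Take $P=\{p\}$, so that $Z=S^{2N-1}$. The first page is free over $\F[T^{\pm1}]$ on $\one$ and the class of a point. The only possible differential counts trajectories with $\kappa=\frac12$ from a minimum $v_-\in S^{2N-1}$ to a maximum $v_+$. These two vectors are linearly independent. A trajectory is counted with weight $T^{\deg\cL}$, where the degree is taken over $\R\times U_1$.

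Write the orbifold as $S^3/\iota$, with $\iota(z_1,z_2)=(z_1,-z_2)$. Unperturbed trajectories with $\kappa=\frac12$ are then $\iota$-equivariant instantons of charge $1$ on $S^4$, and they are regular \cite{AHS}. Each is the sum of a trivial bundle and a standard $\SU(2)$ instanton, with centre $b\in\C\times0$ and scale $\lambda>0$. There are two lifts of $\iota$ to an involution of the rank $2$ summand. Both have eigenvalues $\pm1$ along the fixed sphere, so $\iota$ acts trivially on the other summand. The two lifts give $\deg\cL=1$ and $\deg\cL=-1$. Modulo translation, each family is the open disk $|b|^2+\lambda^2=1$.

For an instanton in one of these disks, transport $\tau$ along $\R\times\{p\}$ and $\phi$ along $\R\times\{y\}$. Let $w$ be the Hermitian product of the two limits of $\phi^{-1}\tau$. It does not depend on $\phi$ or $\tau$. If $w=\langle v_-,v_+\rangle$, then the pairs $(\phi,\tau)$ with limits $v_\pm$ form one free orbit of the stabilizer $S(U(1)\times U(N-2))$. So we must count the preimages of a point of the open unit disk under $w$.

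Near the boundary of the disk of instantons, the curvature is concentrated near a point $b\in U_1$. While $b$ stays away from $p$, the number $w$ is close to $1$. When $b$ is near $p$, compare with transport along $\R\times\{-p\}$. This shows that $w$ is close to the exponential of the flux of $\cL$ through a strip between the two lines. As $b$ passes $p$, that flux changes by approximately $\pm2\pi i$. So $|w|\to1$ at the boundary, with winding number $\pm1$, and $w$ has odd degree.

The counted solutions persist for small $\sigma$. No others appear, since a bubble would leave a constant trajectory and force $v_-$ and $v_+$ to be proportional. The differential of the point class is therefore $(T+T^{-1})\one$.
\end{proof}

\begin{proposition}\label{prop:unlink}
The homology of $U_k$ lies in a single degree. It is generated by $\one$ and is isomorphic to $\F[T_1,\dots,T_k]/(T_1^2+1,\dots,T_k^2+1)$.
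\end{proposition}

\begin{proof}
Use the connected-sum cobordism from $(S^3,U_{k-1})\sqcup(S^3,U_1)$ to $(S^3,U_k)$, in which $\Sigma$ consists of cylinders and $\Gamma$ is a tripod. Filling the incoming ends gives a ball with standard disks, so the flat connections are regular. They identify the product of the incoming critical manifolds with the outgoing one. By Lemma~\ref{lem:leading}, the map $C(U_{k-1})\otimes C(U_1)\to C(U_k)$ is a quasi-isomorphism, and it sends $\one\otimes\one$ to $\one$.
\end{proof}

We will also need the following fact. For a bundle on $S^4$ that is singular along an unknotted sphere,
\begin{equation}\label{eq:parity}
 2\kappa\equiv\deg\cL \pmod 2 .
\end{equation}
If $\deg\cL=0$, obstruction theory identifies the bundle with $\epsilon\oplus\C^{N-1}$ away from a smooth point, so $\kappa$ is an integer. In general we reduce to this case by connected sums with the two bundles above, each of which changes $2\kappa$ by $1$ and $\deg\cL$ by $\pm1$.

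\section{The cube}\label{sec:cube}

Fix a diagram as in Theorem~\ref{thm:main}. Enclose each crossing in a ball, and let $P$ consist of the $4n$ points where $K$ meets the boundaries. We will use at most $n+2$ chords, so \eqref{eq:bound} holds for $N\ge3n+5$. Let $L_2$ be the crossing tangle and let $L_1,L_0$ be its resolutions, numbered as in \cite[section 3]{KM-filt}. We read these indices modulo $3$.

Between any two distinct tangles $L,L'$ of these three there is a saddle cobordism. The saddle is a disk with four sides, which are the arcs of $L$ and $L'$. We let $\tau$ be parallel along $\R\times P$, and we take one side belonging to $L'$ as a chord. A section on $L$ is then sent to a section on $L'$ by the following rule.
\begin{quote}
On the chord the new section is parallel. On the other arc of $L'$ it is chosen so that the section on the four sides extends over the disk.
\end{quote}
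On arcs outside the ball, sections are carried across by homotopy. So the saddle map is linear over the variables of those arcs.

For a set $S$ of crossings and $v\in\{0,1\}^S$, let $K_v$ be the corresponding partial resolution, and put
\[ \mathbf C(S)=\bigoplus_v C(K_v,P). \]
For $v>u$, perform the saddles from $K_v$ to $K_u$ at arbitrary times, modulo an overall translation. These families, together with the differentials of the summands, define a differential on $\mathbf C(S)$, as in \cite{KM-unknot}. By additivity of the index there is a relative $\Z/2N$ grading in which it has degree $-1$. Two choices of data are related by a continuation map. This map respects the filtration by $|v|=\sum_c v(c)$ and is a quasi-isomorphism at each vertex, so it is a quasi-isomorphism.

\begin{lemma}\label{lem:merge}
A planar saddle which merges two components of an unlink sends $\one$ to $\one$.
\end{lemma}

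\begin{proof}
Filling the incoming end gives a ball with standard disks, so Lemma~\ref{lem:leading} applies. A flat connection on the incoming end extends over the cobordism exactly when the two merging components have the same eigenline. On the cycle $(S^{2N-1})^k\times\{0\}$, the chord condition then says that their unit vectors agree. The section is parallel on three sides of the saddle, and therefore on the fourth. The image is $(S^{2N-1})^{k-1}\times\{0\}$.
\end{proof}

\section{Dropping a crossing}\label{sec:drop}

Fix a crossing $c\notin S$. Let $\Theta$ be the boundary of its ball and let $P_c=P\cap\Theta$. We enlarge the ball by a finger so that $y\in\Theta$. Let $C_i$ be the complex $\mathbf C(S)$ formed with $L_i$ in this ball. We will show that the saddle maps $f_i:C_i\to C_{i-1}$ form an exact triangle. The first step reduces this to a statement about an element $\mu_i$ which does not depend on the link outside the ball. The second step computes $\mu_i$ in one example.

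\paragraph{Polygons.}
We arrange the families of \cite[section 7]{KM-unknot} like the polygons of a Fukaya category \cite{Se}. Let $D$ be a disk with boundary punctures, one of them outgoing. Label each side by a ball containing one of the $L_i$, except that the first side may be labelled by the exterior of the ball. To $(\Theta,P_c)\times D$ glue the product of each side with its label. The result has one end for each puncture, modelled on the union of the adjacent labels.

If the labels at a puncture are distinct tangles $L,L'$, then the link $\bar L\cup L'$ is an unknot. We may fill this end with a ball containing a standard disk. Doing so inserts a saddle.

Choose a tree in $D$ with a leg running to each puncture, and let $\tau_p$ be parallel along its copy in $\{p\}\times D$. Sections are carried along the sides by homotopy. At a filled puncture we use the chord and the rule of section~\ref{sec:cube}. At an unfilled puncture between $L$ and $L'$ we need a linear map from the span of the sections on $L$ to the span of those on $L'$. So let $\Lambda_L$ be the Laurent polynomial ring of the two arcs of $L$, and define the \emph{local complex}
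\[ C(L,L')=C(\bar L\cup L',P_c)\otimes_\Lambda\Hom_\F(\Lambda_L,\Lambda_{L'}). \]
The coefficient of a solution is the composite of all these maps around the boundary of $D$. This is the way local systems of infinite rank are used in \cite{Ab}.

A \emph{word}, read from right to left, is a composable sequence of letters. A letter is a saddle $s:L_i\to L_{i-1}$, a reverse saddle $\bar s$, or an element $x$ of a local complex. We need only the words
\[ s,\quad \bar s,\quad x,\quad ss,\quad s\bar s,\quad sx,\quad xs,\quad sss. \]
A word $w$ defines a map $M(w)$ between the complexes $C_i$. For this, $D$ is a strip whose lower side is labelled by the exterior. The letters sit at varying points of the upper side, and the saddles at the crossings of $S$ occur at arbitrary times.

A word of length at least $2$ also defines an element $G(w)$ of a local complex, using polygons with no exterior side. The disk with only an outgoing puncture defines a cycle $u\in C(L,L)$. We fix the data for $G$ and $u$ once and for all, independently of the exterior.

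The tree $\Gamma$ lies in $\{y\}\times D$ and joins the unfilled punctures. When a group of saddles is separated off by a long neck, we add a branch with a free end running through that neck. We remove the branch, and the perturbations that use it, towards the interior of the family. For the listed words, such necks are nested whenever they occur together. So $\Gamma$ has at most one branch point, as section~\ref{sec:bubbles} requires.

The faces of these families give the relations
\begin{align}
 dM(w)+M(w)d&=M(dw)+\sum_{w=w''w'}M(w'')M(w')+\sum M(\cdots G(w_0)\cdots),\label{eq:M}\\
 dG(w)&=G(dw)+\sum G(\cdots G(w_0)\cdots).\label{eq:G}
\end{align}
Here $dw$ replaces $x$ by $dx$, and is zero if there is no letter $x$. The subword $w_0$ has length at least $2$, and in \eqref{eq:G} it is proper.

Grade the local complexes by codimension in the critical manifold, modulo $2N$.

\begin{lemma}\label{lem:local}
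\begin{enumerate}
\item[(a)] If $L\ne L'$, the homology of $C(L,L')$ vanishes in degree $2$.
\item[(b)] Every homology class of degree $0$ in $C(L,L)$ is $\mu u$ for some $\mu\in\Lambda_L$. For each arc $a$ of $L$, the cycle $(T_a+1)^2u$ is a boundary.
\item[(c)] The chain $G(ss)$ has degree $2$. The chains $G(s\bar s)$ and $G(sss)$ have degree $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The critical manifold is $S^{2N-1}\times T^3$. The group ring of its fundamental group is $O=\F[t_1^{\pm1},\dots,t_4^{\pm1}]/(t_1t_2t_3t_4-1)$, where $t_p$ rotates $\tau_p$. As an $O$-module, $\Lambda_L=O/(t_pt_q-1)$, where $p,q$ are the ends of an arc of $L$. By Poincar\'e duality the first page is
\[ H^*(S^{2N-1})\otimes\Ext^*_O(\Lambda_L,\Lambda_{L'}). \]
The elements $t_pt_q-1$ for $L$ and $L'$ are coprime, so only $\Ext^1$ is non-zero. The first page thus lies in degrees $1$ and $2N$.

(b) Now the critical manifold is $(S^{2N-1}\times S^1)^2$, and $\Lambda_L$ is the regular representation of its fundamental group. The first page is $H^*((S^{2N-1})^2)\otimes\Lambda_L$. Its part of degree $0$ is generated over $\Lambda_L$ by the fundamental class with the identity as coefficient. This is the leading term of $u$, by Lemma~\ref{lem:leading}.

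For the second assertion we use a piece of algebra that will recur. Consider a $\Z/2N$-graded complex of free modules over a Laurent polynomial ring in at most four variables, with homology in one degree. \emph{Such a complex is homotopy equivalent to a finite free resolution of its homology.} Indeed, a resolution maps to it quasi-isomorphically, and an acyclic free complex over a ring of finite global dimension is contractible. By Proposition~\ref{prop:unlink}, it follows that $(T_a+1)^2$ is $\Lambda$-linearly null-homotopic on $C(\bar L\cup L,P_c)$. Hence it is null-homotopic on $C(L,L)$.

(c) For $ss$, the surface in the $4$-ball is a M\"obius band, which closes up to a standard $\R P^2$ of self-intersection $+2$ \cite[section 7]{KM-unknot}. For $s\bar s$ it is a standard annulus, and for $sss$ it is the connected sum of this annulus with the same $\R P^2$. The branched double covers are, respectively, a punctured $\overline{\C P}{}^2$, the manifold $S^2\times D^2$, and $(S^2\times D^2)\#\overline{\C P}{}^2$. All have $b_1=b^+=0$.

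So the orbit $\C P^{N-1}$ of the flat connection $\epsilon\oplus\C^{N-1}$ is a regular component of the framed moduli space. The four vectors $\tau_p$ bring its dimension to $2N+2$. There are either two chords, or three chords and one family parameter, so the formal dimension is $2N$ in each case. The outgoing critical manifold has dimension $2N+2$ for $ss$, and $4N$ for the other two words. By \eqref{eq:monotone}, these determine the degrees.
\end{proof}

Gluing in $u$ turns the polygon for $M(x)$ into a product cobordism, whose trees have extra free ends that impose no condition. So $M(u)$ induces the identity on the homology of each vertex of the cube, and it is a quasi-isomorphism. Also $M(\mu u)=\mu M(u)$. Therefore $(T_a+1)^2$ acts as zero on $H(C_i)$ for both arcs of $L_i$. In particular, an element of $\Lambda_{L_i}$ acts invertibly on $H(C_i)$ if it does not lie in the augmentation ideal.

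By parts (a) and (c) of the lemma, we can fix chains $b_i\in C(L_i,L_{i-2})$ with $db_i=G(ss)$. Put
\[ f_i=M(s):C_i\to C_{i-1},\qquad j_i=M(ss)+M(b_i):C_i\to C_{i-2}. \]
By \eqref{eq:M}, $f_i$ is a chain map and $dj_i+j_id=f_{i-1}f_i$.

\begin{lemma}\label{lem:mu}
There is an element $\mu_i\in\Lambda_{L_i}$, independent of the exterior, such that
\[ f_{i-2}j_i+j_{i-1}f_i\simeq\mu_iM(u). \]
The map on the left has degree $0$.
\end{lemma}

\begin{proof}
By \eqref{eq:G}, the chain $z_i=G(sss)+G(sb_i)+G(b_{i-1}s)$ is a cycle. It has degree $0$, so it is homologous to $\mu_iu$ for some $\mu_i$. By \eqref{eq:M}, the map $M(sss)+M(sb_i)+M(b_{i-1}s)$ is a homotopy from the left-hand side to $M(z_i)$.
\end{proof}

\paragraph{A test case.}
We now take $S$ empty and $P=P_c$, and we take the exterior tangle to be the mirror image of $L_2$. Then $C_2$ is the complex of $U_2$, while $C_1$ and $C_0$ are complexes of unknots. The saddle $f_2$ merges two circles, $f_1$ is non-orientable, and $f_0:C_0\to C_2$ splits a circle in two. All our maps are linear over the ring $R=\F[T_1^{\pm1},T_2^{\pm1}]$ of the two exterior arcs. Write $\bar C_i=C_i\otimes_R\F$, where the $T$'s act on $\F$ as $1$.

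\begin{lemma}\label{lem:nonzero}
The maps $\bar f_1:\bar C_1\to\bar C_0$ and $\bar f_0:\bar C_0\to\bar C_2$ are non-zero on homology.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:unlink}, $H(C_2)=R/(T_1^2+1,T_2^2+1)$, while $H(C_1)$ and $H(C_0)$ are copies of
\[ V=R/(T_1+T_2,\;T_1^2+1). \]
Each is a quotient of $R$ by a regular sequence of length $2$ in the augmentation ideal. So each $H(\bar C_i)=\operatorname{Tor}^R(H(C_i),\F)$ has dimension $4$.

The first page for $\bar C_i$ is the homology of the covering of $Z$ that records a section on $L_i$ only. This covering retracts onto the locus where the section is parallel. That locus is $S^{2N-1}\times S^{2N-1}$ for $i=2$, and $S^{2N-1}\times S^1$ for $i=0,1$. So each first page also has dimension $4$, and the spectral sequences degenerate. It is therefore enough to find a non-zero leading term.

Let $i=1$ or $0$. The orbifold group of the saddle cobordism is a quotient of that of its incoming unknot, so the flat connections form the single orbit $\C P^{N-1}$. Filling both ends gives the $\R P^2$ above when $i=1$, and an unknotted sphere when $i=0$. So these connections are regular, and Lemma~\ref{lem:leading} applies.

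Consider the circle in $S^{2N-1}\times S^1$ on which $\tau$ is fixed on one arc of $L_i$ and rotates once on the other. The chord is an arc of $L_{i-1}$, so it joins those two arcs. Its condition therefore holds at exactly one point of the circle, transversely. The class of the circle is sent to the class of a point, which is non-zero.
\end{proof}

\begin{proposition}\label{prop:test}
No $\mu_i$ lies in the augmentation ideal. In the test case, $f_0(\one)=(T_1+T_2)\one$ in homology.
\end{proposition}

\begin{proof}
In the test case, the map $j_2f_0+f_1j_0$ of Lemma~\ref{lem:mu} is the composite
\[ C_0\xrightarrow{\ \Psi=(f_0,j_0)\ }\Cone(f_2)\xrightarrow{\ \Phi=j_2+f_1\ }C_0 . \]
By Lemma~\ref{lem:merge}, $f_2$ is onto in homology, with kernel $(T_1+T_2)H(C_2)\cong V$. So all three complexes in this diagram are homotopy equivalent to free resolutions of $V$ over $R$.

The map $\bar f_0$ factors through $\bar\Psi$, and $\bar f_1$ factors through $\bar\Phi$. So by Lemma~\ref{lem:nonzero}, neither $\bar\Psi$ nor $\bar\Phi$ is zero on homology. Thus $\Psi$ and $\Phi$ represent non-zero elements of $\Ext^a_R(V,V)$ and $\Ext^b_R(V,V)$, with $0\le a,b\le2$. Their composite has degree $0$, so $a+b\equiv0$ modulo $2N$. Hence $a=b=0$.

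Each of $\Psi$ and $\Phi$ is therefore homotopic to multiplication by an element of $R$. Neither element lies in the augmentation ideal, because the reduced maps are non-zero. So both are homotopy equivalences. It follows that $\mu_0$ acts invertibly on $V$, and so is not in the augmentation ideal. Rotating the indices gives the same conclusion for $\mu_1$ and $\mu_2$.

Since $\Psi$ is an equivalence, $f_0(\one)$ generates $(T_1+T_2)H(C_2)$. So it is $(T_1+T_2)\one$ or $(1+T_1T_2)\one$. Solutions with $\kappa=0$ would send $\one$ to a chain of dimension $2N-2$, whereas the outgoing class $\one$ has dimension $4N-2$. By \eqref{eq:monotone}, the contributing solutions have $\kappa=\frac12$. Fill both ends with flat connections and apply \eqref{eq:parity}. The outgoing section has odd total winding number, which excludes the second possibility.
\end{proof}

We return to an arbitrary exterior.

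\begin{corollary}\label{cor:triangle}
The map $(f_2,j_2):C_2\to\Cone(f_1)$ is a quasi-isomorphism. Thus $\mathbf C(S)$ and $\mathbf C(S\cup\{c\})$ are quasi-isomorphic, by a homogeneous map which is linear over the variables of the arcs outside the crossing balls.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:mu} and Proposition~\ref{prop:test}, $f_{i-2}j_i+j_{i-1}f_i$ is a quasi-isomorphism for every $i$. The triangle detection lemma \cite[Lemma 4.2]{OS}, \cite[Lemma 7.1]{KM-unknot} says that, in this situation, each $(f_i,j_i):C_i\to\Cone(f_{i-1})$ is a quasi-isomorphism.
\end{proof}

\begin{corollary}\label{cor:split}
Suppose that a planar saddle from $L_1$ to $L_0$ splits a component of an unlink into two, with variables $T$ and $T'$. Then it sends $\one$ to $(T+T')\one$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:local}, the cycle $G(s\bar s)\in C(L_0,L_0)$ is homologous to $\nu u$, for some $\nu\in\Lambda_{L_0}$ independent of the exterior. By \eqref{eq:M}, $M(s)M(\bar s)$ acts as $\nu$ on homology. The reverse saddle is a merge, so $M(\bar s)\one=\one$, and hence $M(s)\one=\nu\one$. The test case, with its indices rotated, shows that $\nu\equiv T+T'$ modulo $T^2+1$ and $T'^2+1$.
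\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $S$ be the set of all crossings. Applying Corollary~\ref{cor:triangle} $n$ times identifies $I_N(S^3,K)$ with the homology of $\mathbf C(S)$. Filter this complex by $|v|$, and put $X=T+1$ for each circle of each resolution.

By Proposition~\ref{prop:unlink}, the first page at a vertex with $k$ circles is
\[ \F[X_1,\dots,X_k]/(X_1^2,\dots,X_k^2). \]
The edge maps are linear over the variables of the outside arcs, and every circle contains such an arc. A merge sends $1$ to $1$ by Lemma~\ref{lem:merge}. A split sends $1$ to $X+X'$ by Corollary~\ref{cor:split}. These are Khovanov's multiplication and comultiplication. The edges run from $1$-resolutions to $0$-resolutions, so the first page is the Khovanov complex of the mirror diagram, with $h=-|v|$ up to a shift.

The homology at each vertex lies in a single Floer degree, and every edge map is non-zero. So this degree is $|v|$ plus a constant, modulo $2N$. The differential $d^r$ lowers $|v|$ by $r$ and lowers the Floer degree by $1$. It can be non-zero only if $r\equiv1$ modulo $2N$ and $r\le n$, that is, only if $r=1$. So the spectral sequence degenerates at its second page. Each Floer degree contains at most one value of $|v|$, so there is no extension problem, either for the groups or for the operators $T_i$.
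\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:reps}]
Take $N\ge3n+5$ and one marked point. The meridians of a knot are conjugate. So a reflection representation of rank $N$ is the sum of a trivial representation and an irreducible reflection representation $\rho$. The rank $m$ of $\rho$ is at most $n$, because $n$ meridians generate the group.

Rigidity says that the corresponding critical orbit is non-degenerate, so no holonomy perturbation is needed. The stabilizer $S(U(1)\times U(N-m))$ acts transitively on the choices of $\tau$, with kernel $\SU(N-m)$. So $\rho$ contributes to $Z$ the Stiefel manifold $\SU(N)/\SU(N-m)$. Its cohomology is an exterior algebra on $m$ generators, of degrees $2N-1,2N-3,\dots,2N-2m+1$.

Now set $T=1$ in the Floer complex. By the energy spectral sequence, the resulting homology has dimension at most $\sum_\rho2^{\operatorname{rank}\rho}$. By Theorem~\ref{thm:main} and universal coefficients over $\F[T^{\pm1}]$, its dimension is $\dim\ker X+\dim\operatorname{coker}X$, where $X$ acts on $\Kh(K^\dagger)$. Since $X^2=0$, this is at least $\dim\Kh(K^\dagger)=\dim\Kh(K)$.
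\end{proof}

\section{Examples}

\paragraph{Two-bridge knots.}
If $K$ is a two-bridge knot of determinant $p$, then $O_K$ is dihedral of order $2p$, and all its representations are rigid. There is one irreducible reflection representation of rank $1$, and there are $(p-1)/2$ of rank $2$. The bound in Corollary~\ref{cor:reps} is $2p$, which is the dimension of $\Kh(K)$.

The grading gives a finer check. Modulo $2N$, the Poincar\'e polynomials of the two kinds of Stiefel manifold are $1+t$ and $(1+t)(1+t^3)$, up to shifts. Over $\F$, the module $\Kh(K)$ is the tensor product of the reduced homology with $\F[X]/(X^2)$ \cite{Sh}. Taking $N$ large, we find that the Poincar\'e polynomial of the reduced homology, in the grading $h$, has the form
\[ t^a+(1+t^3)\,q(t), \]
where $q$ has non-negative coefficients. This agrees with the known polynomials of the trefoil, the figure-eight knot and $5_2$:
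\begin{align*}
 1+t^2+t^3&=t^2+(1+t^3),\\
 t^{-2}+t^{-1}+1+t+t^2&=1+(1+t^3)(t^{-2}+t^{-1}),\\
 1+t+2t^2+t^3+t^4+t^5&=t^2+(1+t^3)(1+t+t^2).
\end{align*}

\paragraph{The $(4,5)$-torus knot.}
Multiplying the image of each meridian by $i$ identifies reflection representations of rank $2$ with traceless $\SU(2)$ representations. The $(4,5)$-torus knot has four irreducible ones \cite{KM-filt}. So ranks $1$ and $2$ contribute $18$ to the sum in Corollary~\ref{cor:reps}, whereas $\Kh$ has dimension $26$ over $\F$ (see \cite{BHL}). Representations of higher rank, which the $\SU(2)$ theory does not see, are present for this knot. For example, its group maps onto the symmetric group $S_5$, with meridians going to transpositions, and this gives an irreducible reflection representation of rank $4$.

\begin{thebibliography}{99}\small
\bibitem{Ab} M. Abouzaid, Nearby Lagrangians with vanishing Maslov class are homotopy equivalent, \emph{Invent. Math.} 189 (2012).
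\bibitem{AS} M. Abouzaid and I. Smith, Khovanov homology from Floer cohomology, \emph{J. Amer. Math. Soc.} 32 (2019).
\bibitem{AHS} M. F. Atiyah, N. J. Hitchin and I. M. Singer, Self-duality in four-dimensional Riemannian geometry, \emph{Proc. Roy. Soc. London A} 362 (1978).
\bibitem{AB} D. M. Austin and P. J. Braam, Equivariant Floer theory and gluing Donaldson polynomials, \emph{Topology} 35 (1996).
\bibitem{BZ} S. Bai and B. Zhang, Equivariant Cerf theory and perturbative $SU(n)$ Casson invariants, arXiv:2009.01118.
\bibitem{BHL} J. A. Baldwin, M. Hedden and A. Lobb, On the functoriality of Khovanov--Floer theories, \emph{Adv. Math.} 345 (2019).
\bibitem{BC} P. Biran and O. Cornea, Quantum structures for Lagrangian submanifolds, arXiv:0708.4221.
\bibitem{DS} A. Daemi and C. Scaduto, Equivariant aspects of singular instanton Floer homology, arXiv:1912.08982.
\bibitem{Do} S. K. Donaldson, \emph{Floer homology groups in Yang--Mills theory}, Cambridge University Press, 2002.
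\bibitem{DK} S. K. Donaldson and P. B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.
\bibitem{Fr} U. Frauenfelder, The Arnold--Givental conjecture and moment Floer homology, \emph{Int. Math. Res. Not.} (2004).
\bibitem{GHM} E. Gorsky, M. Hogancamp and A. Mellit, Tautological classes and symmetry in Khovanov--Rozansky homology, arXiv:2103.01212.
\bibitem{Kh} M. Khovanov, A categorification of the Jones polynomial, \emph{Duke Math. J.} 101 (2000).
\bibitem{Kr} P. B. Kronheimer, Four-manifold invariants from higher-rank bundles, \emph{J. Differential Geom.} 70 (2005).
\bibitem{KM-yaft} P. B. Kronheimer and T. S. Mrowka, Knot homology groups from instantons, \emph{J. Topol.} 4 (2011).
\bibitem{KM-unknot} P. B. Kronheimer and T. S. Mrowka, Khovanov homology is an unknot-detector, \emph{Publ. Math. IH\'ES} 113 (2011).
\bibitem{KM-filt} P. B. Kronheimer and T. S. Mrowka, Filtrations on instanton homology, arXiv:1110.1290.
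\bibitem{ME} M. Miller Eismeier, Equivariant instanton homology, arXiv:1907.01091.
\bibitem{MMR} J. W. Morgan, T. Mrowka and D. Ruberman, \emph{The $L^2$-moduli space and a vanishing theorem for Donaldson polynomial invariants}, International Press, 1994.
\bibitem{OS} P. Ozsv\'ath and Z. Szab\'o, On the Heegaard Floer homology of branched double-covers, \emph{Adv. Math.} 194 (2005).
\bibitem{Se} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.
\bibitem{Sh} A. Shumakovitch, Torsion of Khovanov homology, \emph{Fund. Math.} 225 (2014).
\bibitem{Wang} J. Wang, Colored $\mathfrak{sl}(N)$ homology and $SU(N)$ representations, arXiv:2211.08409.
\bibitem{Wi} E. Witten, Fivebranes and knots, \emph{Quantum Topol.} 3 (2012).
\bibitem{Xie} Y. Xie, \emph{On the framed singular instanton Floer homology from higher rank bundles}, Ph.D. thesis, Harvard University, 2016.
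\end{thebibliography}

\end{document}
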